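\documentclass[10pt, reqno]{amsart}

\usepackage{amssymb,latexsym}
\usepackage{eucal}

\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Freiheitssatz for cubes]
{The Freiheitssatz for cubes in free products of arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Howie's conjecture asserts that arbitrary groups $A$ and $B$ embed in $(A*B)/\nc{w^m}$ whenever $m\ge2$ and $w$ is not conjugate into a free factor. It has been known for $m\ge 4$ since 1990. We prove it for $m=3$, with no restrictions on $A$, $B$ or $w$, by an argument that covers all $m\ge3$ at once. For example, the equation $w(t)^3=1$ is solvable over any group $G$ unless $w$ is conjugate to an element of $G$.
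\end{abstract}

\maketitle

\section{Introduction}

Magnus \cite{Ma} proved that, in a group with one cyclically reduced defining relator, any set of generators omitting a letter of the relator is a basis of a free subgroup. The analogue of this Freiheitssatz for a quotient $(A*B)/\nc{w}$ says that $A$ and $B$ embed in it. It holds for left-orderable factors, see Chen and Lodha \cite{CL}, and fails in general: the group $\langle a\rangle_2*\langle b\rangle_3$ is the normal closure of $ab$. According to Howie's conjecture \cite[Problem 6.2]{H87}, see also \cite{Ch}, no assumption on the factors is needed if the relator is a proper power $w^m$. This was proved for $m\ge6$ by Gonz\'alez-Acu\~na and Short \cite{GS}, and for $m=5$ and $m=4$ by Howie \cite{H89}, \cite{H90}. We settle the case of cubes.

\begin{thm}
Let $A$ and $B$ be arbitrary groups, let $w\in A*B$ be not conjugate to an element of $A\cup B$, and let $m\ge3$. Then the natural maps of $A$ and $B$ to $(A*B)/\nc{w^m}$ are injective, and the image of $w$ has order exactly $m$.
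\end{thm}

The case $m=2$ of the conjecture is not settled here.

For $m=3$, the Freiheitssatz was known under additional hypotheses. Duncan and Howie \cite{DH} proved it when no letter of $w$ has order two, and Chinyere \cite{C18} extended their approach to words with few such letters. It is known for cyclic factors \cite{BMS}, \cite{Bo}, \cite{FHR}, and for many relators lying in a subgroup generated by two conjugates of letters, see Howie and Shwartz \cite{HS} and Chinyere and Howie \cite{CH1}.

Letters of order two defeat the usual small cancellation argument, which requires every face of a diagram to have six neighbours. For instance, let $c\in A$ and $b_1,b_2,b_3\in B$ be distinct involutions. Each word $cb_ic$ is its own inverse, so a face labelled $(cb_1cb_2cb_3)^3$ can be surrounded by five faces.

We now state some consequences of the Theorem.

\begin{corollary}
Let $\FF$ be the free product of arbitrary groups $G_\alpha$, $\alpha\in I$, and let $m\ge3$. If $w\in\FF$ is not conjugate to an element of $G_\alpha$, then $G_\alpha$ embeds in $\FF/\nc{w^m}$.
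\end{corollary}

\begin{corollary}
Let $G$ be any group, let $w(t)\in G*\langle t\rangle_\infty$ be not conjugate to an element of $G$, and let $m\ge 3$. Then the equation $w(t)^m=1$ has a solution in a group containing $G$.
\end{corollary}

For exponent sum one in $t$ and all $m\ge2$, this is due to Klyachko and Lurye \cite{KL}. For any nonzero exponent sum, it follows from the recent preprint \cite{OA}, which we do not use. Corollary~2 also allows exponent sum zero.

\begin{corollary}
A free product of two nontrivial groups is never the normal closure of a cube.
\end{corollary}

\begin{corollary}
Let $A,B,C$ be groups, let $c\in C$ have finite order $m\ge3$, and let $w\in A*B$ be not conjugate to an element of $A\cup B$. Then $A$, $B$ and $C$ embed in $(A*B*C)/\nc{wc}$.
\end{corollary}

Our argument shares its diagrams with, and in outline resembles, the method that Ivanov and Klyachko \cite{IK} used to bound the genus of powers in free products. They put one car on every period of every face of a diagram and give all cars the same schedule, which depends only on the place in the word and alternates between the two factors. This confines collisions to irregular vertices, which the car-crash lemma of \cite{Kl} then counts.

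Their faces carry positive powers of $w$ only. Ours carry both $w^m$ and $w^{-m}$, and cars on such faces cannot be kept apart in time. Our common schedule instead prescribes the \emph{height} at which a car passes each place. Collisions still occur, but the schedule can be chosen so that they happen only on a track with one fork, unless a simpler argument applies. Where they use the car-crash lemma, we use a count of sign changes in the manner of Cauchy's lemma on convex polyhedra \cite{Ca}.

Two ideas are borrowed. The construction of heights adapts the tower argument for stackings of Louder and Wilton \cite{LW}. For one family of words we merge faces into larger ones and treat the letters of a cyclic subgroup as a single symbol, as in \cite{HS}, \cite{CH1}.

Sect.~2 reduces the Theorem to a statement about spherical diagrams. Schedules are constructed in Sect.~3, and the proof is completed in Sect.~4.

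\section{Preliminaries}

Let $\FF=A*B$, where $A\cap B=\{1\}$, and let $m\ge3$. \emph{Letters} are nontrivial elements of $A\cup B$, and $\equiv$ denotes equality of words. We may assume that $w$ is a cyclically reduced word of length at least two. We may also assume that $w$ is not a proper power, since the Theorem for $v$ and $sm$ implies the Theorem for $v^s$ and $m$.

Call $w$ \emph{exceptional} if some cyclic permutation of $w$ has the form
\begin{equation}\label{exc}
Py_1Py_2\dots Py_k,
\end{equation}
where $P\equiv P^{-1}$ is a nonempty reduced word and the letters $y_1,\dots,y_k$ lie in a cyclic subgroup $C$ of $A$ or $B$. In this case we choose \eqref{exc} with $P$ as short as possible, replace $w$ by this word, and put $H=\langle P,C\rangle$. The word $P$ has order two, and it begins and ends with letters of the factor that does not contain $C$. Hence $H=\langle P\rangle_2*C$. Every element of $H$ is conjugate in $H$ to an element of $\langle P\rangle\cup C$ or to a cyclically reduced word
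\begin{equation}\label{hw}
Pz_1Pz_2\dots Pz_l,\qquad l\ge1,\quad z_i\in C\setminus\{1\}.
\end{equation}

If $w$ is not exceptional, put $H=\langle w\rangle$. In both cases, $K$ denotes the normal closure of $w^m$ in $H$.

The following lemma is known, see \cite{BMS}, \cite{HS}, \cite{CH1}. We include its short proof.

\begin{lemma}\label{spell}
The element $w$ has order $m$ in $H/K$, and no nontrivial element of $K$ is conjugate in $\FF$ to an element of $A\cup B$. If $w$ is exceptional and a word \eqref{hw} lies in $K$, then $l\ge3$.
\end{lemma}

\begin{proof}
Only the exceptional case needs proof. Let $C=\langle b\rangle$ have order $q$. Put $\zeta=e^{\pi i/q}$, or $\zeta=2$ if $q=\infty$. Sending $P$ and $b$ to
$$
X=\begin{pmatrix} i&t\\0&-i\end{pmatrix},\qquad
Y=\begin{pmatrix}\zeta&0\\1&\zeta^{-1}\end{pmatrix}
$$
defines a homomorphism $H\to SL_2(\mathbb C[t])/\{\pm I\}$. If $b^j\ne1$, the lower left entry $c_j$ of $Y^j$ is a nonzero constant, and
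$$
XY^j=\begin{pmatrix} i\zeta^j+c_jt&\zeta^{-j}t\\-ic_j&-i\zeta^{-j}\end{pmatrix}.
$$
By induction on $l$, the matrix of a word \eqref{hw} has upper left entry and trace of degree exactly $l$, and lower left entry of degree exactly $l-1$.

Let $\tau$ be the trace of the matrix $W$ of $w$. By the Cayley--Hamilton theorem, $W^m-S(\tau)W$ is scalar for a certain polynomial $S$ of degree $m-1$. So every element of $K$ is scalar modulo the polynomial $f=S(\tau)$, whose degree is $k(m-1)\ge2$. Neither $X$ nor $Y^j$, where $b^j\ne1$, is scalar modulo $f$. If \eqref{hw} lies in $K$, then $f$ divides a nonzero polynomial of degree $l-1$, whence $l\ge3$. Finally, choosing $t$ so that $\tau=2\cos(\pi/m)$, we obtain a homomorphism $H/K\to PSL_2(\mathbb C)$ under which $w$ has order $m$.
\end{proof}

We next define a finite set $\Om$ of \emph{positions}, which are directed gaps between letters. Each position $p$ has a successor $p'$ and a reverse $\bar p$, and it \emph{admits} certain letters, those that can be read next.

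If $w\equiv x_1\dots x_n$ is not exceptional, then $\Om=\Om_+\cup\Om_-$, where $\Om_\pm=\{(i,\pm)\mid i\in\mathbb Z/n\mathbb Z\}$. The positions $(i,+)$ and $(i,-)$ are the reverses of each other, and $(i,\pm)'=(i\pm1,\pm)$. Each position $p$ admits one letter $\la(p)$, namely $\la(i,+)=x_i$ and $\la(i,-)=x_{i-1}^{-1}$. Put $\gamma_{(i,\pm)}=x_1\dots x_{i-1}$ for $1\le i\le n$.

If $w$ is exceptional and $P\equiv x_1\dots x_{\ell-1}$, then $\Om=\mathbb Z/\ell\mathbb Z$, $p'=p+1$ and $\bar p=1-p$. A position $p\ne0$ admits only $x_p$, and $0$ admits all letters of $C$. Put $\gamma_p=x_1\dots x_{p-1}$ for $1\le p\le\ell$, and note that $\gamma_{\bar p}=P\gamma_p$.

In both cases the successor of $\ov{p'}$ is $\bar p$, and $\ov{p'}$ admits the inverses of the letters admitted by $p$. Moreover,
\begin{equation}\label{coset}
H\gamma_{\bar p}=H\gamma_p,\qquad \gamma_px\in H\gamma_{p'}\quad\text{if $p$ admits $x$}.
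\end{equation}
The \emph{type} of $p$ is the factor containing the letters it admits. The types of $p'$ and $\bar p$ differ from that of $p$. We will use the following observation.

\begin{enumerate}
\item[(U)] If $w$ is not exceptional, then distinct positions $p$ give distinct infinite words $\la(p)\la(p')\la(p'')\dots$.
\end{enumerate}

Indeed, $w$ is not a proper power, so otherwise $w^{-1}$ is a cyclic permutation of $w$. This means that $x_i=x_{r-i}^{-1}$ for some $r$ and all $i$. Since the letters alternate between the factors, $r$ is even. Then $w$ is exceptional, with $k=1$ and $y_1=x_{r/2}$.

An \emph{overlap} is a pair of sequences $p_0,\dots,p_s$ and $q_0,\dots,q_s$ of successive positions such that $p_i\ne q_i$ for all $i$, and $p_i,q_i$ admit a common letter for all $i<s$. Two distinct positions are \emph{separated} if there is no overlap in which both occur among $p_0,\dots,p_s$. Reversing an overlap gives an overlap, so the reverses of separated positions are separated.

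\medskip

We use diagrams over free products as in \cite{H83}, \cite{IK}. A \emph{diagram} $\D$ is a connected map on the oriented sphere with at least one edge. Each vertex is an $A$-vertex or a $B$-vertex, each edge joins vertices of different kinds, and each corner is labelled by an element, possibly trivial, of the group of its vertex.

An oriented edge $e$, going from $e_-$ to $e_+$, lies in the counterclockwise boundary $\p F$ of exactly one face $F$. Let $e'$ be the next edge of $\p F$, and let $\ph(e)$ be the label of the corner $ee'$. The label of $F$ read from $e$ is the product $u(e)=\ph(e)\ph(e')\dots$ taken once around $\p F$. The edges entering a vertex of degree $d$ can be listed cyclically as $f_1,\dots,f_d$ with $f_{i+1}=(f_i')^{-1}$, and the label of the vertex is $\ph(f_1)\dots\ph(f_d)$.

We require every face to carry a \emph{mark}, which is a conjugacy class of $H$ whose elements are conjugate in $\FF$ to the label of the face. A face is \emph{regular} if its mark lies in $K$, and a vertex is \emph{regular} if its label is $1$. A diagram is \emph{bad} if exactly one of its vertices and faces is irregular.

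Suppose that no corner is labelled $1$. Then the label of each face is cyclically reduced. By the conjugacy theorem for free products, it is a cyclic permutation of a word representing the mark, of the form $w^j$ with $j\ne0$ or, in the exceptional case, of the form \eqref{hw}. Fix such an identification for each face. It gives every oriented edge $e$ a position $\pi(e)$, which admits $\ph(e)$ and satisfies $\pi(e')=\pi(e)'$. Let
$$
\pi^*(e)=\ov{\pi(e^{-1})}
$$
be the position on the other side of $e$, read in the direction of $e$. A diagram is \emph{reduced} if no corner is labelled $1$ and $\pi(e)\ne\pi^*(e)$ for all $e$.

\begin{lemma}\label{red}
If the Theorem fails for $w$ and $m$, then there is a reduced bad diagram.
\end{lemma}

\begin{proof}
We may assume that $g=v_1\dots v_s$, where the $v_i$ are conjugates of $w^{\pm m}$, and either $g\in A\setminus\{1\}$ or $g=w^j$ with $m\nmid j$. Inserting $1$'s, write each $v_i$ as an alternating product that begins and ends with an element of $B$.

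Draw $s$ polygons that share only one $A$-vertex $o$, and label all corners at $o$ by $1$. Let the other inner corners of the $i$th polygon spell $v_i$, and give each outer corner the label inverse to the inner one. All vertices are regular, and in a suitable arrangement the outer face has label $g^{-1}$. If $g=w^j$, mark the outer face by $g^{-1}$, which is not in $K$ by Lemma~\ref{spell}. If $g\in A$, relabel the appropriate outer corner at $o$ by $g$ and mark the outer face by $1$. In both cases we get a bad diagram.

Among bad diagrams, choose $\D$ with the fewest faces and then with the fewest edges. Suppose that $\ph(e)=1$ for some $e$, and put $f=e'$.

\smallskip
Case 1: $f=e^{-1}$. If $e$ is not the only edge, delete it and multiply the labels of the two adjacent corners at $e_-$. This gives a smaller bad diagram. If $e$ is the only edge, the face and the vertex $e_-$ have the same label. By Lemma~\ref{spell} they are both regular or both irregular, so $\D$ is not bad.

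\smallskip
Case 2: $f\ne e^{-1}$. Regard $\D$ as a set of polygons with sides glued in pairs. Replace the pairs $\{e,e^{-1}\}$, $\{f,f^{-1}\}$ by $\{e,f\}$, $\{e^{-1},f^{-1}\}$. The corner $ef$ becomes a regular vertex of degree one, and the rest of $e_+$ keeps its label.

If $e_-\ne f_+$, these two vertices merge and their labels multiply. We get a bad diagram of the same size, to which Case~1 applies.

If $e_-=f_+$, this vertex splits into two, with labels $g_1,g_2$ whose product is the old label. The sphere splits into spheres $\D_1,\D_2$, each with fewer faces. If the old vertex was irregular, then some $g_i\ne1$ and $\D_i$ is bad. Otherwise $g_1g_2=1$ and the irregular cell lies in, say, $\D_1$. Then $\D_2$ is bad if $g_2\ne1$, and $\D_1$ is bad if $g_2=1$.

\smallskip
Thus a minimal bad diagram has no corner labelled $1$. Now suppose that $\pi(e)=\pi^*(e)$, and put $\gamma=\gamma_{\pi(e)}$.

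\smallskip
Case 3: $e$ and $e^{-1}$ belong to different faces. By \eqref{coset}, we have $u(e)=\gamma^{-1}r_1\gamma$ and $u(e^{-1})=\gamma^{-1}r_2\gamma$, where $r_1,r_2\in H$ represent the marks of these faces. Erase $e$, multiply the adjacent corner labels at each of its ends, and mark the new face by $r_1r_2$. At least one $r_i$ lies in $K$, so this is a bad diagram with fewer faces.

\smallskip
Case 4: $e$ and $e^{-1}$ belong to the same face $F$, so that $e$ is a bridge of the graph. By \eqref{coset}, the words read along $\p F$ from $e$ to $e^{-1}$ and from $e^{-1}$ to $e$ equal $\gamma^{-1}r_1\gamma$ and $\gamma^{-1}r_2\gamma$, where $r_1,r_2\in H$ and $r_1r_2$ represents the mark of $F$. Let $\D_1$ consist of $e$ and everything on the side of $e_+$. Label its corner at $e_-$ by $1$, and mark what remains of $F$ by $r_1$. Define $\D_2$ symmetrically.

If $F$ is irregular, then some $r_i\notin K$ and $\D_i$ is bad. Otherwise the irregular cell lies in, say, $\D_1$. Then $\D_2$ is bad if $r_2\notin K$, and $\D_1$ is bad if $r_2\in K$. So there is a bad diagram, no larger than $\D$, with a corner labelled $1$. This is impossible, and hence $\D$ is reduced.
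\end{proof}

\section{Car Schedules}

Until Lemma~\ref{sepexc}, we assume that $w$ is not exceptional. A \emph{schedule} is a function $h:\Om\to\mathbb R$ with the following properties.

\begin{enumerate}
\item[(S1)] $h(\bar p)=-h(p)$, and positions of different types have different values of $h$.
\item[(S2)] If $\la(p)=\la(q)$, then $\sgn(h(p)-h(q))=\sgn(h(p')-h(q'))$.
\item[(S3)] The maximum $M$ of $h$ is attained both on $\Om_+$ and on $\Om_-$.
\end{enumerate}

We call $h(p)$ the \emph{height} of $p$. Informally, one car runs along each period of each face, and every car passes the position $p$ at height $h(p)$. By (S1) and (S3), the height $-M$ is also attained on both $\Om_+$ and $\Om_-$, so $-h$ is a schedule too. Schedules exist: give height $1$ to the positions of type $A$ and height $-1$ to those of type $B$.

The \emph{track} of $h$ is a directed graph $\G$ whose vertices are the values of $h$ and whose edges are the pairs $(h(p),\la(p))$, $p\in\Om$. Such an edge has label $\la(p)$ and goes from $h(p)$ to $h(p')$, which is well defined by (S2). The words $w$ and $w^{-1}$ trace closed directed paths that cover $\G$ and share the vertex $M$. So $\G$ is strongly connected.

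The \emph{mirror} is the involution of $\G$ that changes the sign of each vertex and takes the edge of $p$ to the edge of $\ov{p'}$. It reverses directions and inverts labels. By (S1), it fixes no vertex.

\begin{lemma}\label{track}
There is a schedule $h$ for which one of the following holds.
\begin{enumerate}
\item[(a)] The mirror fixes no edge of $\G$.
\item[(b)] The track consists of three directed paths, disjoint except for their ends: a \emph{stem} from a vertex $-\xi$ to $\xi$, and two \emph{branches} from $\xi$ to $-\xi$. The mirror interchanges the branches, and each branch has at least two edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a schedule $h$ with the largest number of distinct values. Let $\G$ have $2\nu_0$ vertices, $\nu_1$ edges fixed by the mirror, and $2\nu_2$ other edges. Consider the mirror-invariant real functions $\psi$ on the edges whose sum along the closed path of $w$ is zero. They form a vector space of dimension at least $\nu_1+\nu_2-1$.

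Take such a $\psi$, and write $\psi(p)$ for its value on the edge of $p$. There is a function $g:\Om_+\to\mathbb R$ with $g(p')-g(p)=\psi(p)$. Extend it to $\Om$ by $g(\bar p)=-g(p)$. Since $\psi$ is mirror-invariant, the equality $g(p')-g(p)=\psi(p)$ holds on $\Om_-$ as well. Adding a constant to $g$ on $\Om_+$ subtracts it on $\Om_-$. So we may assume that the maximum of $g$ over the positions of height $M$ is attained in both $\Om_+$ and $\Om_-$.

For small $\varepsilon>0$, the function $h+\varepsilon g$ is a schedule. Indeed, strict inequalities between values of $h$ persist, and this gives (S1) and (S3). It also gives (S2), except when $\la(p)=\la(q)$ and $h(p)=h(q)$. In that case $\psi(p)=\psi(q)$, so $g(p)-g(q)=g(p')-g(q')$.

By the choice of $h$, the value $g(p)$ depends only on $h(p)$. Thus every $\psi$ is the coboundary of an odd function on the vertices of $\G$. Therefore $\nu_1+\nu_2-1\le\nu_0$, and the excess of the number of edges over the number of vertices is
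$$
\nu_1+2\nu_2-2\nu_0\le 2-\nu_1 .
$$

If $\nu_1=0$, we have (a). Let $\nu_1\ge1$. The excess is nonnegative because $\G$ is strongly connected. If it is zero, then $\G$ is a directed cycle, and (S3) contradicts (U). So the excess is $1$, and $\nu_1=1$.

Hence exactly one vertex $\xi$ has two outgoing edges. By symmetry, $-\xi$ is the only vertex with two incoming edges. Strong connectivity now shows that $\G$ consists of a stem and two branches. The mirror takes the stem to itself, so it fixes the middle edge of the stem. Since it fixes no other edge, it interchanges the branches.

It follows that the stem has a label $P\equiv P^{-1}$, the branches have labels $\beta$ and $\beta^{-1}$, and $w$ is a cyclic permutation of
\begin{equation}\label{blocks}
P\beta^{\varepsilon_1}P\beta^{\varepsilon_2}\dots P\beta^{\varepsilon_k},\qquad \varepsilon_i=\pm1 .
\end{equation}
As $w$ is not exceptional, $\beta$ is not a single letter.
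\end{proof}

In case (b), let the two edges leaving $\xi$ have labels $y_1,y_2$ and end at $\eta_1,\eta_2$. The letters $y_1,y_2$ are distinct and lie in the same factor, so $z=y_1^{-1}y_2$ is a letter. Replacing $h$ by $-h$ if necessary, we may assume the following.

\begin{enumerate}
\item[(S4)] No position $q$ satisfies $\la(q)=z$, $h(q)<-\eta_1$ and $h(q')>\eta_2$.
\end{enumerate}

Indeed, if (S4) fails for both $h$ and $-h$, then there are $q,r$ with $\la(q)=\la(r)=z$, $h(q)<-\eta_1<h(r)$ and $h(q')>\eta_2>h(r')$. This contradicts (S2).

In case (a), we use the existence of stackings, due to Louder and Wilton \cite[Lemma 16]{LW}, in the following form. \emph{Let a cyclically reduced word in a free group, which is not a proper power, be written along the edges of a circle. Then the vertices of the circle can be linearly ordered so that, for any two oriented edges with the same label, the initial vertices are in the same order as the terminal ones.}

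\begin{lemma}\label{sepa}
In case {\rm(a)}, $\Om_+$ contains two separated positions.
\end{lemma}

\begin{proof}
Cut the closed path of $w$ in $\G$ at all its visits to $M$ and $-M$. Call the resulting paths \emph{blocks}, and regard the mirror image of a block as its inverse. No block is its own inverse, since the mirror fixes no vertex or edge. So $w$ becomes a word $\widehat w$ in a free group, which is cyclically reduced and is not a proper power. Each position $p$ of height $\pm M$ determines a vertex of the circle of $\widehat w$, and only $p$ and $\bar p$ determine this vertex. Order the vertices as in the result just quoted.

By (S3), there is a block $X$ from $M$ to $-M$ and a block $Y$ from $-M$ to $M$. The path $X^{-1}$ also goes from $M$ to $-M$, so $Y\ne X^{\pm1}$. Choose a nonzero homomorphism from the free group to $\mathbb Z$ that vanishes on $\widehat w$ and on all blocks other than $X^{\pm1},Y^{\pm1}$. Its partial sums along $\widehat w$ define a nonconstant function $g$ on the vertices of the circle.

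Reorder the vertices first by $g$ and then by the old order. The new order still has the quoted property. Let $a,b\in\Om_+$ be the positions at the largest and the smallest vertex. Since $g(a)>g(b)$, each of the two arcs between $a$ and $b$ contains $X^{\pm1}$ or $Y^{\pm1}$. So each arc contains positions of both heights $M$ and $-M$.

Suppose that $(p_i),(q_i)$ is an overlap with $\{p_0,p_s\}=\{a,b\}$. By (S2), the sign of $h(p_i)-h(q_i)$ does not depend on $i$. It is nonnegative when $h(p_i)=M$ and nonpositive when $h(p_i)=-M$, so it is zero. Hence the two sequences trace the same path in $\G$ and read the same blocks.

We have $q_i\ne p_i$, and $q_i\ne\bar p_i$ because $h(q_i)=h(p_i)$. So at each cut the two sequences are at distinct vertices of the circle, and the order of these vertices is the same at all cuts. But $p_i$ is the larger one when $p_i=a$ and the smaller one when $p_i=b$. This contradiction shows that $a$ and $b$ are separated.
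\end{proof}

For exceptional words, a lexicographic order takes the place of a schedule.

\begin{lemma}\label{sepexc}
If $w$ is exceptional, then $\Om$ contains two separated positions.
\end{lemma}

\begin{proof}
For a divisor $d$ of $\ell$, define a function $\mu_d$ on $\Om=\mathbb Z/\ell\mathbb Z$ as follows. Put $\mu_d(p)=*$ if $d\mid p$ and $p$ admits a letter of $C$. Otherwise put $\mu_d(p)=x_p$.

If $d<\ell$, then $d$ is not a period of $\mu_d$. Indeed, otherwise $x_p\in C$ for all nonzero multiples $p$ of $d$. Then $d>1$, as $x_1\notin C$, and $P\equiv Qz_1Q\dots z_rQ$, where $Q\equiv x_1\dots x_{d-1}$ and $z_i\in C$. Since $Q$ is both a prefix and a suffix of $P\equiv P^{-1}$, we have $Q\equiv Q^{-1}$. This contradicts the minimality of $P$ in \eqref{exc}.

Put $d_0=1$. While $d_j<\ell$, let $d_{j+1}$ be the least period of $\mu_{d_j}$ that is a multiple of $d_j$. We obtain divisors $1=d_0<d_1<\dots<d_s=\ell$. Order the letters and the symbol $*$ arbitrarily, and order infinite sequences lexicographically. Put
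$$
\Sigma_j(p)=(\mu_{d_j}(p),\ \mu_{d_j}(p+1),\ \dots),
$$
and compare positions by the tuples $(\Sigma_0(p),\dots,\Sigma_{s-1}(p))$, again lexicographically.

For $p\ne q$, let $j$ be the largest index with $d_j\mid p-q$. Then $\Sigma_i(p)=\Sigma_i(q)$ for $i<j$, and $\Sigma_j(p)\ne\Sigma_j(q)$. So the order is linear, and the same index $j$ decides between $p+1$ and $q+1$. If $p$ and $q$ admit a common letter, then $\mu_{d_j}(p)=\mu_{d_j}(q)$, so $p<q$ if and only if $p+1<q+1$. Thus the order of $p_i$ and $q_i$ is constant along every overlap. Consequently, the largest and the smallest positions are separated.
\end{proof}

\section{Proof of Theorem}

Suppose that the Theorem fails, and let $\D$ be a reduced bad diagram given by Lemma~\ref{red}. We will assign weights in $[0,3/2]$ to its corners so that the total weights $\om(F)$ of faces and $\om(v)$ of vertices satisfy the following.

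\begin{enumerate}
\item[(W1)] $\om(v)\le 2d(v)-4$ for every regular vertex $v$, where $d(v)$ is its degree.
\item[(W2)] $\om(F)\ge4$ for every regular face $F$.
\end{enumerate}

This yields a contradiction. Indeed, by Euler's formula,
$$
8=\sum_F\bigl(4-\om(F)\bigr)+\sum_v\bigl(4-2d(v)+\om(v)\bigr),
$$
while the regular cells contribute at most $0$ and the single irregular cell contributes at most $4$.

A regular vertex has degree at least two. Call a regular vertex of degree two a \emph{joint}. A \emph{zone} is a subpath of the boundary of a face all of whose interior vertices are joints. If $e_+$ is a joint, then $\pi^*(e')=\pi^*(e)'$, and both $\pi(e)$ and $\pi^*(e)$ admit $\ph(e)$. Since $\D$ is reduced, the positions $\pi(e)$ and $\pi^*(e)$ along a zone form an overlap. Corners at joints always receive weight $0$.

First suppose that $w$ is exceptional or that case (a) of Lemma~\ref{track} holds. By Lemmas \ref{sepa} and \ref{sepexc}, there are separated positions $a,b$. The boundary of a regular face passes alternately through $a$ and $b$, or through $\bar a$ and $\bar b$, at least three times each. For exceptional $w$ this follows from Lemma~\ref{spell}, and otherwise from $m\ge3$. So the face has at least six corners that are not at joints. Give all such corners weight $2/3$. Then (W2) holds, and (W1) holds because $2d/3\le2d-4$ for $d\ge3$.

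\medskip
It remains to consider case (b), with a schedule satisfying (S4). The \emph{colour} of an edge $e$ is
$$
\sigma(e)=\sgn\bigl(h(\pi(e))-h(\pi^*(e))\bigr)
=\sgn\bigl(h(\pi(e))+h(\pi(e^{-1}))\bigr)\in\{+,-,0\}.
$$
Edges of colour $0$ are the places of collision. Clearly $\sigma(e^{-1})=\sigma(e)$. By (S2), the colour is constant along zones. A corner $ee'$ that is not at a joint receives the weight given by the following table.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccc}
 & \sigma(e')=+ & \sigma(e')=- & \sigma(e')=0\\ \hline
\sigma(e)=+ & 0 & 1 & 3/2\\
\sigma(e)=- & 1 & 0 & 1/2\\
\sigma(e)=0 & 1/2 & 3/2 & 1
\end{array}
$$

The total weight of a vertex other than a joint is the sum of these numbers over a cyclic sequence of colours, that of its incoming edges. The same is true for a face, with the sequence of colours of its maximal zones. (By (U), the boundary of a face cannot pass through joints only.)

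Call two consecutive terms $-,+$ of such a sequence a \emph{rise}. If the sequence has no zeros, its total weight is twice the number of rises. Otherwise the zeros cut it into \emph{runs} of nonzero terms, possibly empty, one run following each zero. The table gives the following rule.

\begin{enumerate}
\item[(R)] An empty run contributes $1$ to the total weight. A nonempty run with $j$ rises contributes $2+2j$.
\end{enumerate}

\emph{Proof of} (W1). Let $v$ be a regular vertex of degree $d\ge3$ with incoming edges $f_1,\dots,f_d$, where $f_{i+1}=(f_i')^{-1}$. Write $p_i=\pi(f_i)$, $a_i=\la(p_i)$ and $s_i=\sigma(f_i)$. Then $a_1\dots a_d=1$ and
\begin{equation}\label{col}
s_{i+1}=\sgn\bigl(h(p_i')+h(p_{i+1})\bigr).
\end{equation}
The position $\ov{p_i'}$ has letter $a_i^{-1}$ and successor $\bar p_i$. Comparing it with $p_{i+1}$, we obtain two facts.

\begin{enumerate}
\item[(V1)] If $s_{i+1}=0$ and $a_ia_{i+1}\ne1$, then $\ov{p_i'}$ and $p_{i+1}$ have the same height and different letters. So this height is $\xi$, and $\{a_i^{-1},a_{i+1}\}=\{y_1,y_2\}$. This cannot happen for both $i-1$ and $i$, because then $h(p_i)=\xi$ and $h(p_i')=-\xi$, whereas the branches have at least two edges.
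\item[(V2)] If $a_ia_{i+1}=1$, then $s_{i+1}=\sgn\bigl(h(p_{i+1}')+h(p_i)\bigr)$ by (S2).
\end{enumerate}

If no $s_i$ is zero, then $\om(v)$ is even and at most $d$, so $\om(v)\le2d-4$. Suppose that some $s_i$ is zero. By (R), a run of length $r$ contributes at most $r+1$, except that a nonempty run of the form $-,+,\dots,-,+$ contributes $r+2$. Each run of the latter form, with the zero before it, uses at least three edges. So $\om(v)\le d+\lfloor d/3\rfloor$, which is enough for $d\ge5$. For $d=4$, the only sequence of weight greater than $4$ is $(0,0,-,+)$. For $d=3$, a sequence of weight greater than $2$ either has at least two zeros or is $(0,-,+)$. We exclude these possibilities.

Let $d=3$. The letters $a_i$ are nontrivial, so $a_ia_{i+1}\ne1$ for all $i$. By (V1), there is at most one zero. Suppose that $(s_2,s_3,s_1)=(0,-,+)$. By (V1), there are two cases. If $(a_1^{-1},a_2)=(y_2,y_1)$, then $a_3=z$, $h(p_2')=\eta_1$ and $h(p_1)=-\eta_2$. Now \eqref{col} gives
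$$
h(p_3)<-\eta_1,\qquad h(p_3')>\eta_2,
$$
so $q=p_3$ violates (S4). If $(a_1^{-1},a_2)=(y_1,y_2)$, then in the same way $a_3=z^{-1}$, $h(p_3)<-\eta_2$ and $h(p_3')>\eta_1$. So $q=\ov{p_3'}$ violates (S4).

Let $d=4$ and $s_2=s_3=0$. We show that $s_4=s_1$. By (V1), either $a_1a_2=1$ or $a_2a_3=1$. In the first case, (V2) for $s_2$ and \eqref{col} for $s_3$ give $h(p_1)=h(p_3)$. Also $a_3a_4=1$, so
$$
s_4=\sgn\bigl(h(p_4')+h(p_3)\bigr)=\sgn\bigl(h(p_4')+h(p_1)\bigr)=s_1 .
$$
In the second case, (V2) for $s_3$ and \eqref{col} for $s_2$ give $h(p_1')=h(p_3')$. Also $a_4a_1=1$, so
$$
s_1=\sgn\bigl(h(p_1')+h(p_4)\bigr)=\sgn\bigl(h(p_3')+h(p_4)\bigr)=s_4 .
$$
This proves (W1).

\medskip
\emph{Proof of} (W2). Let $F$ be a regular face. By the height of an edge $e$ of $\p F$ we mean $h(\pi(e))$. These heights trace the closed path of $w$ or $w^{-1}$ in $\G$ at least three times. An edge of height $M$ has colour $+$ or $0$, and an edge of height $-M$ has colour $-$ or $0$. If the colour $0$ does not occur on $\p F$, then (S3) gives at least three rises, and $\om(F)\ge6$.

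Suppose that the colour $0$ occurs and that $\om(F)<4$. By (R), no run contains a rise, and one of the following holds.

\begin{enumerate}
\item[(i)] $\p F$ is a union of at most three zones of colour $0$.
\item[(ii)] $\p F$ consists of one zone or two consecutive zones of colour $0$, together with a path $Q$ that has no edges of colour $0$.
\end{enumerate}

A \emph{passage} is a maximal subpath of $\p F$ whose edges have heights in the interior of a branch. With $k$ as in \eqref{blocks}, there are at least $3k$ passages.

We claim that a zone of colour $0$ meets at most $k-1$ passages. Along such a zone, $\pi(e)$ and $\pi^*(e)$ have equal heights. Suppose that the zone meets $k$ passages, and let $e$ be an edge of the zone in the first of them. The infinite paths in $\G$ traced from $\pi(e)$ and from $\pi^*(e)$ start at the same vertex and use the same first $k$ branches. Both sequences of branches have period $k$, so the two paths coincide. Since $\pi(e)\ne\pi^*(e)$, this contradicts (U).

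The claim rules out (i). In case (ii), it shows that $Q$ contains at least $3k-2(k-1)=k+2$ consecutive passages, together with everything between them.

If the vertex $M$ lies on the stem, then so does $-M$, and $Q$ traverses the stem at least twice. Otherwise $M$ and $-M$ lie in the interiors of different branches. By (S3), $\p F$ uses both branches, so among any $k+1$ consecutive passages there is one through $-M$ followed by one through $M$. In either case, $Q$ contains an edge of height $-M$ and a later edge of height $M$. Their colours are $-$ and $+$, so the run of $Q$ contains a rise. This contradiction proves (W2), and the Theorem follows.

\medskip
For Corollary~1, take $A=G_\alpha$ and let $B$ be the free product of the other factors. If $w$ is conjugate into $B$, use the retraction onto $A$, and otherwise apply the Theorem. Corollaries 2 and 3 follow from Corollary~1. For Corollary~4, note that $w$ has order $m$ in $(A*B)/\nc{w^m}$. So the group in question is the free product of this quotient and $C$, amalgamated along $w=c^{-1}$. This deduction was used for short words in \cite{CH2}.

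\end{document}
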